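# Nonlinear inviscid damping with prescribed profile for the Couette flow in a 2D isentropic compressible fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nonlinear isentropic Euler equations on $\mathbb T\times\mathbb R$ near the Couette flow with constant density. Generic sound waves grow in the linearized dynamics, so inviscid damping cannot hold uniformly for all small perturbations. We prove that it holds on an infinite-dimensional family of solutions.

For every Mach number, and every profile of Gevrey class below 2 with zero $x$-average, there is a smooth solution, global in the future, whose vorticity scatters to that profile. The profile need not be small. No shock forms, and the velocity converges to the Couette flow at the incompressible rates $t^{-1}$ and $t^{-2}$. Conversely, every solution that converges to the Couette flow with Gevrey-bounded vorticity and sufficiently decaying acoustic part belongs to this family.

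## 1. Introduction

The motion of an inviscid isentropic gas is governed by

$$\partial_t\tilde\rho+\operatorname{div}(\tilde\rho\,\boldsymbol u)=0,\qquad \partial_t\boldsymbol u+\boldsymbol u\cdot\nabla\boldsymbol u+\frac{1}{M^2\tilde\rho}\nabla P(\tilde\rho)=0. \tag{1.1}$$

Here $(x,y)\in\mathbb T\times\mathbb R$ with $\mathbb T=\mathbb R/2\pi\mathbb Z$, and $M>0$ is the Mach number. The pressure $P$ is smooth with $P'>0$, analytic near $1$, and normalized by $P'(1)=1$. All polytropic laws are included. We perturb the homogeneous Couette flow, writing

$$\tilde\rho=1+\rho,\qquad \boldsymbol u=(y,0)+\boldsymbol v,\qquad \omega=\partial_xv^y-\partial_yv^x .$$

We denote by $Q[\boldsymbol v]=\nabla\Delta^{-1}\operatorname{div}\boldsymbol v$ the irrotational part of the velocity.

For an incompressible fluid, Bedrossian and Masmoudi [6] proved that small perturbations of Gevrey class below 2 are mixed by the Couette flow, and that the velocity converges to a shear flow. This is *nonlinear inviscid damping*. Their regularity threshold is sharp by the work of Deng and Masmoudi [11]. The theorem was extended to monotone shear flows in [16, 22] and to variable density in [10].

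For a compressible fluid, Antonelli, Dolce and Marcati [3] solved the linearized problem, confirming predictions from the physics literature such as [9]. They use the conservation of $\rho+\omega$ to reduce the dynamics to a $2\times2$ system at each frequency, which they symmetrize with time-dependent multipliers. For generic data, $\rho$ and $Q[\boldsymbol v]$ grow like $t^{1/2}$. The linear theory now covers shear flows near Couette [4], non-isentropic fluids [26] and a class of monotone shear flows [20]. The symmetrization has also been used for stratified fluids [7, 5].

The nonlinear stability results for the compressible Couette flow at high Reynolds number [15, 18, 19] rely on viscosity. For instance, [18] requires perturbations of size $O(\mathrm{Re}^{-1})$, and so gives no information on (1.1). To our knowledge, it was not known whether (1.1) has any nontrivial solution that undergoes inviscid damping.

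There are two obstacles. First, a bound $\sup_t\|\rho(t)\|_{L^2}\le C\varepsilon$ cannot hold for all data of size $\varepsilon$, since dividing by $\varepsilon$ and letting $\varepsilon\to0$ would contradict [3]. Second, sound waves steepen. Shocks form from small data near a state of rest [23, 2], and are predicted for sheared waves [14]. Known non-stationary global smooth solutions come from other mechanisms, such as expansion [12], dispersion in three dimensions [25] or a varying entropy [24].

### 1.1. Statement of the results

We write $f^\sharp(t,X,Y)=f(t,X+tY,Y)$ for a function in the moving frame. We denote by $f_0$ the $x$-average and set $f_{\ne}=f-f_0$. Throughout the paper $1/2<s<1$ is fixed, and

$$\|f\|_{\mathcal G^\lambda}=\big\|e^{\lambda\langle K\rangle^s}\widehat f\,\big\|_{L^2(\mathbb Z\times\mathbb R)},\qquad K=(k,\eta),\qquad \langle K\rangle=\max\{1,|k|,|\eta|\}.$$

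A solution is *smooth* if $\tilde\rho>0$ and $(\rho,\boldsymbol v)$ is continuous in time with values in $H^\infty=\bigcap_NH^N$.

**Theorem 1.1.** *Let $M>0$ and $0<\lambda<\lambda_0$. Let $\Xi_\infty\in\mathcal G^{\lambda_0}$ be real, with zero $x$-average. There are $T\ge1$, $C>0$ and a smooth solution of (1.1) on $[T,\infty)$ such that, for all $t\ge T$,*

$$\|\omega^\sharp(t)-\Xi_\infty\|_{\mathcal G^\lambda}\le Ct^{-1}, \tag{1.2}$$

$$\|\rho^\sharp(t)\|_{\mathcal G^\lambda}+\|Q[\boldsymbol v]^\sharp(t)\|_{\mathcal G^\lambda}\le Ct^{-3}, \tag{1.3}$$

$$\|t\,(v^x)^\sharp(t)-\partial_X^{-1}\Xi_\infty\|_{\mathcal G^\lambda}+\|t^2(v^y)^\sharp(t)-\partial_X^{-1}\Xi_\infty\|_{\mathcal G^\lambda}\le Ct^{-1}. \tag{1.4}$$

*If $\varepsilon=\|\Xi_\infty\|_{\mathcal G^{\lambda_0}}$ is small enough, then $T$ is independent of $\Xi_\infty$ and $C\lesssim\varepsilon$. In this case the solution extends smoothly to $[0,\infty)$, with $\|(\rho,\boldsymbol v)(0)\|_{H^N}\le C_N\varepsilon$ for every $N$.*

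Since (1.1) is autonomous, a translation in time turns each of these solutions into a global one, whatever the size of the profile.

The second theorem identifies the family. We call a smooth solution on a half-line *damped* if $\|\boldsymbol v(t)\|_{L^2}\to0$ and, for some $\lambda_0>0$ and $b>2$,

$$\limsup_{t\to\infty}\Big(\|\omega^\sharp\|_{\mathcal G^{\lambda_0}}+t^b\|\rho^\sharp\|_{\mathcal G^{\lambda_0}}+t^b\|Q[\boldsymbol v]^\sharp\|_{\mathcal G^{\lambda_0}}\Big)<\infty. \tag{1.5}$$

A derivative in $y$ costs a factor $t$, so $b>2$ is the range in which (1.5) makes $\operatorname{div}\boldsymbol v$ integrable in time.

**Theorem 1.2.** *For every damped solution, $\omega^\sharp(t)$ converges in $L^2$ to a profile $\Xi_\infty\in\mathcal G^{\lambda_0}$ with zero $x$-average. Two damped solutions with the same profile coincide wherever both are defined.*

Thus the maximal damped solutions are in bijection with the real zero-average profiles in $\bigcup_{\lambda>0}\mathcal G^\lambda$.

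**Remark 1.3 (Rates).** If $\Xi_\infty\neq0$, then (1.4) gives $\|v^x\|_{L^2}\approx t^{-1}$ and $\|v^y\|_{L^2}\approx t^{-2}$. These rates are faster by $t^{1/2}$ than the linear bounds of [3] for the solenoidal velocity with general data.

**Remark 1.4 (Instability).** The symmetry $(t,x,v^y)\mapsto(-t,-x,-v^y)$ produces smooth, uniformly Lipschitz solutions that leave the Couette flow at $t=-\infty$. The flow is therefore nonlinearly unstable in $L^2$, even among solutions without shocks.

**Remark 1.5 (Scope).** We prescribe the final profile. We do not prove that every small initial vorticity can be completed to the datum of a damped solution. The zero-average condition says that the limiting shear is exactly the Couette flow, and other limits are not treated. The range $s>1/2$ is that of [6], but we do not prove that it is optimal here.

### 1.2. Strategy of proof

We solve from $t=+\infty$, as Caglioti and Maffei [8] did for Landau damping; see also [17]. As in Grenier's method [13], we build an approximate solution whose accuracy beats the growth allowed by an energy estimate.

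The first step rests on the reduction and symmetrization of [3]. Their bound on the acoustic propagator is two-sided, so it can be used backward in time. It selects one linear solution without growing sound waves for each value of $\rho+\omega$. A Picard iteration around this solution gains $t^{-1/2}$ at each step. It also loses derivatives, so we stop after finitely many steps.

The second step controls the error. The vorticity does not decay, so the usual energy estimate grows exponentially. We need a polynomial bound, for a profile of any size. Three devices provide it.

1. A good unknown, in the spirit of Alinhac [1], extends the conservation of $\rho+\omega$ to the perturbed flow. It removes the leading action of sound on the vorticity.
2. The remaining growth occurs near the critical times $t=\eta/k$. It is absorbed by a simplified form of the multiplier of [6].
3. The profile couples critical modes strongly to non-critical ones, but only weakly in the opposite direction. A large constant weight on the critical modes therefore replaces any smallness assumption.

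**Outline of the paper.** Section 2 treats the linearized problem with data at infinity. In Section 3 we construct the approximate solutions, state the stability estimate and deduce both theorems. The estimate is proved in Section 4.

**Notations.** In the moving frame we set

$$\nabla=(\partial_X,\partial_Y),\qquad \nabla_L=(\partial_1,\partial_2)=(\partial_X,\partial_Y-t\partial_X),\qquad \nabla_L^\perp=(-\partial_2,\partial_1).$$

The symbol of $-\Delta_L$ is $p=k^2+(\eta-kt)^2$. We put $n=|k|/\sqrt p$ for $k\ne0$ and $n=0$ for $k=0$. For $t\ge1$,

$$\sqrt p\lesssim t\langle K\rangle,\qquad \langle K\rangle\lesssim t\sqrt{1+p}, \tag{1.6}$$

$$p^{-1/2}\le n\le 2\langle K\rangle/t,\qquad |\partial_tp|\le2np\qquad(k\ne0). \tag{1.7}$$

Multipliers are identified with their symbols. Implicit constants may depend on $M$, $P$ and $s$.

## 2. The linearized problem with data at infinity

Let $V=\boldsymbol v^\sharp$ and $R=M^{-1}\int_1^{1+\rho^\sharp}\sqrt{P'(\tau)}\,\tau^{-1}d\tau$. Near $R=0$, the density $\rho^\sharp=MR+\dots$ is an analytic function of $R$. The sound speed is $M^{-1}+\kappa(R)$, with $\kappa$ analytic and $\kappa(0)=0$. Set

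$$U=JV:=(V_1-tV_2,\;V_2).$$

Then $V\cdot\nabla_L=U\cdot\nabla$, $\nabla_L\cdot V=\nabla\cdot U$ and $J\nabla_L^\perp=\nabla^\perp$. For $z=(R,V)$, the system (1.1) becomes the symmetric hyperbolic system

$$\partial_tz=\mathcal Lz+\mathcal N(z), \tag{2.1}$$

where

$$\mathcal Lz=-\frac1M\begin{pmatrix}\nabla_L\cdot V\\ \nabla_LR\end{pmatrix}-\begin{pmatrix}0\\V_2\mathbf e_1\end{pmatrix},\qquad \mathcal N(z)=-U\cdot\nabla z-\kappa(R)\begin{pmatrix}\nabla_L\cdot V\\ \nabla_LR\end{pmatrix}.$$

We use the classical local theory for such systems [21]. Data in $H^\infty$ generate a unique smooth solution in both time directions. It continues as long as its $H^3$ norm is bounded and the density stays in a compact subset of $(0,\infty)$.

Fix $\lambda_0>0$. For a function defined for large $t$, and continuous with values in $H^\infty$, we write

$$f=O(t^{-a})\quad\text{if}\quad\limsup_{t\to\infty}t^a\|f(t)\|_{\mathcal G^\lambda}<\infty\ \text{ for every }\lambda<\lambda_0 .$$

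Orders add under products, since $\mathcal G^\lambda$ is an algebra. A multiplier bounded by $Ct^{-c}\langle K\rangle^N$ improves the order by $c$. If $R,R'$ decay at a positive rate and $R-R'=O(t^{-a})$, then $\kappa(R)-\kappa(R')=O(t^{-a})$.

For $a\ge0$, we say that $z=(R,V)$ belongs to $\mathcal X_a$ if

$$JV_{\ne}=O(t^{-a-2}),\quad R_{\ne}=O(t^{-a-3}),\quad (R_0,V_{2,0})=O(t^{-a-\frac52}),\quad V_{1,0}=O(t^{-a-\frac32}). \tag{2.2}$$

In particular, $z=O(t^{-a-1})$. We also set

$$D=\nabla_L\cdot V,\qquad \Omega=\nabla_L^\perp\cdot V,\qquad \Xi=\Omega+MR .$$

**Proposition 2.1.**

(i) *Let $\Xi_\infty=O(1)$ be independent of time, with zero $x$-average. There is exactly one solution $z^{\rm lin}\in\mathcal X_0$ of $\partial_tz=\mathcal Lz$ with $\Xi_{\ne}=\Xi_\infty$, and it has zero $x$-average. Every solution of $\partial_tz=\mathcal Lz$ in $\mathcal X_0$ is of this form.*

(ii) *Let $a>0$ and $F\in\mathcal X_{a+1}$. There is exactly one solution $z=\mathcal IF\in\mathcal X_a$ of $\partial_tz=\mathcal Lz+F$.*

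We write $F=(F_R,F_V)=(F_R,F_1,F_2)$ and treat the average and the fluctuation separately.

### 2.1. The $k=0$ mode

The averages solve

$$\partial_t(R_0,V_{2,0})+\tfrac1M\partial_Y(V_{2,0},R_0)=(F_R,F_2)_0,\qquad \partial_tV_{1,0}=-V_{2,0}+F_{1,0}. \tag{2.3}$$

The first system generates a unitary group on $L^2$ and on each $\mathcal G^\lambda$. If its right-hand side is $O(t^{-b-1})$ with $b>0$, it has exactly one solution tending to zero in $L^2$. By Duhamel's formula, that solution is $O(t^{-b})$.

### 2.2. Symmetrization of the other modes

For $k\ne0$ we have $V=\nabla_L\Delta_L^{-1}D+\nabla_L^\perp\Delta_L^{-1}(\Xi-MR)$. The linear system is then equivalent to

$$\partial_t\Xi=\nabla_L^\perp\cdot F_V+MF_R,\qquad \partial_tR=-\tfrac1MD+F_R, \tag{2.4}$$

$$\partial_tD=\frac{\partial_tp}{p}D+\Big(\frac pM+\frac{2Mk^2}{p}\Big)R-\frac{2k^2}{p}\Xi+\nabla_L\cdot F_V .$$

We subtract the density that balances $\Xi$ and apply the weights of [3]:

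$$m=\frac{2Mk^2}{p^2+2M^2k^2},\qquad Z=\big(p^{-\frac14}(R-m\Xi),\ p^{-\frac34}D\big).$$

This gives

$$\partial_tZ=\begin{pmatrix}-c_1&-c_2\\ c_3&c_1\end{pmatrix}Z+H,\qquad H=\begin{pmatrix}p^{-\frac14}\big(F_R-\partial_t(m\Xi)\big)\\ p^{-\frac34}\nabla_L\cdot F_V\end{pmatrix}, \tag{2.5}$$

with $c_1=\partial_tp/(4p)$, $c_2=\sqrt p/M$ and $c_3=c_2+2Mk^2p^{-3/2}$.

**Lemma 2.2** ([3, Section 3.1]). *The propagator $\Phi$ of the homogeneous part of (2.5) satisfies $|\Phi(t,t')|\le C(M)$ for all $t,t'\ge0$, $k\neq0$ and $\eta\in\mathbb R$.*

*Proof.* We recall the argument of [3]. The quadratic form

$$\sqrt{c_3/c_2}\,|Z_1|^2+\sqrt{c_2/c_3}\,|Z_2|^2+\frac{2c_1}{\sqrt{c_2c_3}}\operatorname{Re}(Z_1\bar Z_2)$$

is conserved when the coefficients are frozen. It is comparable to $|Z|^2$, because $1\le c_3/c_2\le1+2M^2$ and $c_1^2/(c_2c_3)\le1/8$. These two ratios are rational functions of $t$ of bounded degree, and $c_1$ changes sign at most once. Hence the coefficients of the form have uniformly bounded total variation. Grönwall's lemma applies in both time directions. ∎

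By (1.7), $|m|\lesssim n^4$ and $|\partial_tm|\lesssim n^5$. Suppose that, for some $a\geq0$ and $0<b\le a+4$, the nonzero modes satisfy

$$\Xi,\ t\partial_t\Xi=O(t^{-a}),\qquad F_R,\ t^{-1}\nabla_L\cdot F_V=O(t^{-b-1}). \tag{2.6}$$

Then $H=O(t^{-b-3/2})$. By Lemma 2.2, the only solution of (2.5) tending to zero in $L^2$ is

$$Z(t)=-\int_t^\infty\Phi(t,t')H(t')\,dt'=O(t^{-b-\frac12}).$$

For this solution,

$$R_{\ne},\ t^{-1}D_{\ne}=O(t^{-b}). \tag{2.7}$$

*Proof of Proposition 2.1.* In case (ii), the first equation in (2.4) gives $\partial_t\Xi_{\ne}=O(t^{-a-1})$, and we integrate it from infinity. In case (i), we take $\Xi=\Xi_\infty$, $a=0$ and $F=0$.

Since $\nabla_L\cdot F_V=\nabla\cdot JF_V$, condition (2.6) holds with $b=a+3$ in both cases. Thus $R_{\ne}=O(t^{-a-3})$ and $D_{\ne}=O(t^{-a-2})$, and

$$JV_{\ne}=J\nabla_L\Delta_L^{-1}D_{\ne}+\nabla^\perp\Delta_L^{-1}(\Xi-MR)_{\ne}=O(t^{-a-2}).$$

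Integrating (2.3) from infinity gives the two remaining bounds in (2.2).

Conversely, take a homogeneous solution in $\mathcal X_0$. Its $\Xi_{\ne}$ is constant, while $Z$ and the averages tend to zero. It is therefore the solution just constructed. Applying this to the difference of two solutions gives the uniqueness in (ii). ∎

## 3. The nonlinear problem

### 3.1. Approximate solutions

**Lemma 3.1.** *If $z,z'\in\mathcal X_0$ and $z-z'\in\mathcal X_a$, then $\mathcal N(z)-\mathcal N(z')\in\mathcal X_{a+3/2}$.*

*Proof.* First take $z'=0$ and $a=0$. Write $U\cdot\nabla=U_{1,0}\partial_X+\widetilde U\cdot\nabla$, where $U_{1,0}=O(t^{-3/2})$ and $\widetilde U=O(t^{-2})$. The first operator annihilates averages, and its output has zero average. Hence (2.2) gives

$$J(U\cdot\nabla V)=U\cdot\nabla U=O(t^{-\frac72}),\qquad U\cdot\nabla R=O(t^{-\frac92}),$$

$$(U\cdot\nabla V_2)_0=O(t^{-4}),\qquad (U\cdot\nabla V_1)_0=O(t^{-3}).$$

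Moreover $\kappa(R)=O(t^{-5/2})$, while $\nabla_L\cdot V$ and $\nabla_LR$ are $O(t^{-2})$. The terms containing $\kappa$ are therefore $O(t^{-9/2})$, and $O(t^{-7/2})$ after applying $J$. These are the bounds defining $\mathcal X_{3/2}$.

In general, $\mathcal N(z)-\mathcal N(z')$ is a sum of the same products with one factor replaced by a difference. That factor gains $t^{-a}$. ∎

Given a profile, define $\mathcal Tz=z^{\rm lin}+\mathcal I\mathcal N(z)$. By Proposition 2.1 and Lemma 3.1, $\mathcal T$ maps $\mathcal X_0$ into $z^{\rm lin}+\mathcal X_{1/2}$, and

$$z-z'\in\mathcal X_a\quad\Longrightarrow\quad\mathcal Tz-\mathcal Tz'\in\mathcal X_{a+\frac12}. \tag{3.1}$$

Since $z^{\rm lin}$ has zero average, every element of $z^{\rm lin}+\mathcal X_{1/2}$ satisfies

$$U,\ V_{1,0}=O(t^{-2}),\qquad R,\ V_{2,0}=O(t^{-3}). \tag{3.2}$$

Elements of the range of $\mathcal T$ also satisfy

$$\partial_tV=-V_2\mathbf e_1-\tfrac1M\nabla_LR+O(t^{-\frac52}). \tag{3.3}$$

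So, for $\lambda_2<\lambda_0$, the following quantity stays bounded on them as $t\to\infty$:

$$[z](t)=t^2\|(JV,\,V_{1,0},\,\partial_tV)\|_{\mathcal G^{\lambda_2}}+t^3\|R\|_{\mathcal G^{\lambda_2}}.$$

Let $z^0=z^{\rm lin}$ and $z^{j}=\mathcal Tz^{j-1}$. By (3.1), $z^j-z^{j-1}\in\mathcal X_{j/2}$. The residual of $z^j$ is therefore

$$\mathcal Lz^j+\mathcal N(z^j)-\partial_tz^j=\mathcal N(z^j)-\mathcal N(z^{j-1})=O(t^{-\frac{j+5}2}). \tag{3.4}$$

Furthermore $z^j-z^1\in\mathcal X_1$, which together with (3.3) gives $[z^j-z^1](t)\to0$. Hence

$$\limsup_{t\to\infty}\,[z^j](t)\ \text{ is independent of }j\ge1. \tag{3.5}$$

### 3.2. The stability estimate and the proofs of the theorems

The main estimate says that errors grow at most polynomially backward in time.

**Proposition 3.2.** *Let $0<\lambda_1<\lambda_2$ and $C_0>0$. There are $T_0\ge2$ and $q>0$ with the following property. Let $T_0\le T<T'$, and let $\bar z\in C^1([T,T'];H^\infty)$ satisfy $[\bar z]\le C_0$. Set $f=\mathcal L\bar z+\mathcal N(\bar z)-\partial_t\bar z$. Let $z_*\in\mathcal G^{\lambda_2}$, and assume that on $[T,T']$*

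$$d(t):=(T')^q\|z_*-\bar z(T')\|_{\mathcal G^{\lambda_2}}+\int_t^{T'}\tau^q\|f(\tau)\|_{\mathcal G^{\lambda_2}}\,d\tau\le t^{-4}.$$

*Then the smooth solution of (2.1) with $z(T')=z_*$ exists on $[T,T']$, and*

$$\|z(t)-\bar z(t)\|_{\mathcal G^{\lambda_1}}\le d(t).$$

We first deduce the two theorems.

*Proof of Theorem 1.1.* Fix $\lambda<\lambda_1<\lambda_2<\lambda_0$. Choose $C_0$ larger than the common value in (3.5), and let $T_0,q$ be given by Proposition 3.2. Only now choose $j\ge2q+6$. By (3.4) and (3.5), there is $T\ge T_0$ such that $\bar z=z^j$ satisfies

$$[\bar z](t)\le C_0,\qquad \|f(t)\|_{\mathcal G^{\lambda_2}}\le t^{-q-5}\qquad(t\ge T).$$

For each $T'>T$, apply the proposition with $z_*=\bar z(T')$. We obtain solutions on $[T,T']$ with $\|z-\bar z\|_{\mathcal G^{\lambda_1}}\le t^{-4}$. On compact time intervals, these solutions and their time derivatives are bounded in every $H^N$. As $T'\to\infty$, a subsequence converges locally, with all derivatives, to a smooth solution $z$ on $[T,\infty)$. The bound passes to the limit by weak lower semicontinuity.

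From here on we use the $O$-notation with $\lambda_1$ in place of $\lambda_0$. Then $z-\bar z\in\mathcal X_1$, so $z\in z^{\rm lin}+\mathcal X_{1/2}$ and (3.2) holds. This proves (1.3), because

$$Q[\boldsymbol v]^\sharp=\nabla_L\Delta_L^{-1}\nabla\cdot U_{\ne}+V_{2,0}\mathbf e_2 .$$

By (3.2) we also have $\mathcal N(z)=O(t^{-3})$, so (2.4) gives $\partial_t\Xi_{\neq}=O(t^{-2})$. Since $\Xi_{\ne}\to\Xi_\infty$ and $\Omega_0=-\partial_YV_{1,0}=O(t^{-2})$, we obtain (1.2). The estimate (1.4) follows from (1.2), (3.2) and the identities

$$t\partial_XV_1=\Omega+\partial_YV_1-\partial_XV_2,\qquad t^2V_2=tV_1-tU_1 .$$

Finally, suppose $\varepsilon\le1$. Then $C_0$, and hence $q$ and $j$, can be chosen independently of the profile. The construction of $z^j$ uses finitely many linear and product estimates. So $T$ is also uniform, and all the bounds on $z^j$, $f$ and $z$ carry a factor $\varepsilon$. In particular, $\|z(T)\|_{H^N}\le C_N\varepsilon$.

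On the fixed interval $[0,T]$, the classical energy inequality gives $\big|\frac{d}{dt}\|z\|_{H^N}\big|\le C_N\|z\|_{H^N}$ for $N\geq3$, as long as $\|z\|_{H^3}$ is small. For small $\varepsilon$, this continues the solution to $t=0$. ∎

*Proof of Theorem 1.2.* We first show that a damped solution belongs to $\mathcal X_0$. We may assume $2<b\le3$. The Helmholtz decomposition and (1.5) give

$$U_{\ne}=O(t^{1-b}),\qquad V_{\ne}=O(t^{-1}),\qquad V_2=O(t^{-2}),\qquad R,\ V_{2,0}=O(t^{-b}).$$

Averaging the equation for $V_1$ yields

$$\partial_tV_{1,0}=-(1-\Omega_0)V_{2,0}-(U_{\ne}\cdot\nabla V_{1,\ne})_0=O(t^{-b}).$$

Since $V_{1,0}\to0$ in $L^2$, both $V_{1,0}$ and $U$ are $O(t^{1-b})$. It follows that

$$\mathcal N_R=O(t^{1-2b}),\qquad J\mathcal N_V=O(t^{2-2b}),\qquad \mathcal N_V=O(t^{-b}).$$

Thus (2.6) holds for $F=\mathcal N(z)$, with $a=0$ and with $b$ replaced by $b'=\min\{2b-2,3\}$. Also $Z\to0$. By (2.7), $R_{\ne}$ and $Q[\boldsymbol v]^\sharp_{\ne}$ are $O(t^{-b'})$, so $U_{\ne}=O(t^{1-b'})$.

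Consequently $(\mathcal N_R,\mathcal N_2)_0=O(t^{-1-b'})$, and Section 2.1 gives $(R_0,V_{2,0})=O(t^{-b'})$. We have replaced $b$ by $b'$. After finitely many steps we reach $b=3$, and then $z\in\mathcal X_0$.

Now $z-\mathcal I\mathcal N(z)\in\mathcal X_0$ solves the homogeneous linear equation. By Proposition 2.1, it equals $z^{\rm lin}$ for some zero-average profile $\Xi_\infty$. Hence $z=\mathcal Tz$ and $\Omega\to\Xi_\infty$. By (1.5) and Fatou's lemma, $\Xi_\infty\in\mathcal G^{\lambda_0}$.

Let $z,\bar z$ be damped solutions with the same profile, and work with the smaller of their two radii. Both are fixed points of $\mathcal T$. By (3.1), $z-\bar z$ decays faster than any power of $t$. Moreover $[\bar z]$ is bounded for large times. Apply Proposition 3.2 with $f=0$ and $z_*=z(T')$, and let $T'\to\infty$. This gives $z=\bar z$ for large times, and local uniqueness completes the proof. ∎

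## 4. The weighted estimate

This section proves Proposition 3.2. Constants may depend on $\lambda_1,\lambda_2,C_0$. They never depend on $t,T,T'$ or on the truncation parameter $\Lambda$ introduced below.

### 4.1. The Fourier multipliers

For $t,\ell\ge1$, define

$$\nu(t,\ell)=\max_{j\ge1}\frac1{1+|t-\ell/j|},\qquad W(t,\ell)=\sum_{j\ge1}\int_{-\ell/j^2}^{\ell/j^2}\mathbf 1_{\{\tau\le t-\ell/j\}}\frac{d\tau}{1+|\tau|},$$

where $j$ runs over the integers. The function $W$ records the growth accumulated at the critical times $\ell/j$.

**Lemma 4.1.** *The function $W$ is locally Lipschitz and nondecreasing in $t$. With derivatives understood almost everywhere,*

$$0\le W\lesssim\sqrt\ell,\qquad \partial_tW\ge\nu-\frac2t, \tag{4.1}$$

$$|\partial_\ell W|\lesssim\ell^{-\frac12}+\frac t\ell,\qquad |W(t,\ell)-W(t,\ell')|\lesssim|\ell-\ell'|^{\frac12}. \tag{4.2}$$

*Proof.* We have $W\le2\sum_j\log(1+\ell/j^2)\le2\pi\sqrt\ell$.

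Call $j$ *active* if $|t-\ell/j|\le\ell/j^2$. An active index satisfies $j=1$ or $|j-\ell/t|\le2$, so there are at most six of them. The derivative $\partial_tW$ is the sum of $(1+|t-\ell/j|)^{-1}$ over the active indices.

If $t\le2\ell$, the index realizing $\nu$ is active. For $\ell\le t\le2\ell$ this index is $j=1$. For $\ell/(j+1)\le t\le\ell/j$, the nearest endpoint is at distance at most $\ell/(2j(j+1))\le\ell/(j+1)^2$. If $t>2\ell$, then $\nu\le2/t$. This proves (4.1).

Next, $j+|jt-\ell|\ge\max\{1,\ell/t,\operatorname{dist}(\ell,t\mathbb Z)\}$ for every $j\geq1$. Therefore

$$|\partial_\ell W|\le\sum_{j\ge1}\frac2{j^2+\ell}+\sum_{j\text{ active}}\frac1{j+|jt-\ell|}\lesssim\frac1{\sqrt\ell}+\frac1{1+\ell/t+\operatorname{dist}(\ell,t\mathbb Z)}.$$

This gives the first bound in (4.2). For the second, integrate over an interval of length $h$. The term $\ell^{-1/2}$ contributes at most $2\sqrt h$. If $h\le t$, the last term contributes at most $C\log(1+h)$.

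If $h>t$, the interval is covered by at most $3h/t$ periods $[it,(i+1)t]$. Each contributes at most $2\log(1+t/(1+i))\lesssim\sqrt{t/(1+i)}$, and the sum is at most $C\sqrt h$. ∎

Set $\delta=s-\frac12$, $\lambda_*=(\lambda_1+\lambda_2)/2$ and $\lambda(t)=\lambda_*-t^{-\delta}$. Fix

$$\max\{\lambda_1,s\lambda_*\}<\lambda'<\lambda_*<\lambda''<\lambda_2,$$

and take $T_0$ so large that $\lambda(T_0)\ge\lambda'$. Let $\Lambda\ge(T')^2$ and $\ell=\min\{\langle K\rangle,\Lambda\}$. We define

$$A=\langle K\rangle^6\exp\big(\lambda(t)\ell^s+C_*W(t,\ell)\big),\qquad \mu=t^{-1}+t^{-2s}\ell^s,\qquad \nu=\nu(t,\ell).$$

The constant $C_*$ is chosen in Section 4.3 and depends only on $M$. The truncation at $\Lambda$ justifies all computations for smooth solutions. By Lemma 4.1, $A$ is nondecreasing in time and

$$\langle K\rangle^6e^{\lambda'\ell^s}\le A\lesssim e^{\lambda''\langle K\rangle^s},\qquad \frac{\partial_tA}{A}\ge\delta t^{-1-\delta}\ell^s+C_*\Big(\nu-\frac2t\Big). \tag{4.3}$$

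To select the critical modes, let $\chi=\chi_0(\sqrt p/t)$. Here $0\le\chi_0\le1$ is smooth, equal to $1$ on $[0,\frac18]$ and equal to $0$ on $[\frac14,\infty)$.

Below we always have $K=K'+K''$, and $\ell',\ell''$ are the values of $\ell$ at $K',K''$.

**Lemma 4.2.** *For $T_0\le t\le T'$ the following hold.*

(i) *We have $n\le3\nu$ everywhere, and $n\lesssim\mu$ where $\sqrt p\ge t/8$. Moreover $|\partial_t\chi|\lesssim\mu$, and $\langle K\rangle\le t^2\mu$ on the support of $\chi$.*

(ii) *The ratios $\mu(K)/\mu(K')$, $\nu(K)/\nu(K')$ and their reciprocals are at most $2\langle K''\rangle$. Also $A(K)\lesssim A(K')e^{\lambda''\langle K''\rangle^s}$.*

(iii) *If $k''\ne0$, then*

$$\chi(K)\,n(K')+\frac{n(K)}{\sqrt{1+p(K')}}\lesssim\langle K''\rangle\,\mu(K).$$

*Proof.* (i) Let $k\neq0$. If $\ell\ge t^2$, the choice $j=\lceil\ell/t\rceil$ gives $\nu\ge1/2$. Otherwise $\ell=\langle K\rangle$. In that case, if $|\eta|\ge|k|$, the choice $j=|k|$ gives $n\le\sqrt2\,\nu$. If $|\eta|<|k|$, then $n\le\sqrt2/t$ and $\nu\ge1/(2t)$.

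For the other claims, note that

$$t^{-2}\min\{\langle K\rangle,t^2\}\le t^{-2s}\ell^s\le\mu .$$

Suppose $\sqrt p\ge t/8$. If $|\eta|\le|k|t/2$, then $n\le2/t$. Otherwise $n\le\min\{1,16|\eta|/t^2\}$. In both cases $n\lesssim\mu$. Where $\partial_t\chi\neq0$ we have $t/8\le\sqrt p\le t/4$, so $|\partial_t\chi|\lesssim n+1/t\lesssim\mu$. Finally, $\langle K\rangle\le t^2$ on the support of $\chi$.

(ii) We have $|\ell-\ell'|\le\ell''$, and $1/\nu\ge1$ is 1-Lipschitz in $\ell$. This bounds the ratios. The bound on $A$ follows from $\ell^s\le(\ell')^s+(\ell'')^s$, (4.2) and $s>1/2$.

(iii) If $\langle K''\rangle\ge t/2$, use $\mu\ge1/t$. Otherwise

$$\sqrt{p(K)}+\sqrt{p(K')}\ge\sqrt{p(K'')}\ge t/2 .$$

So at least one of the two terms on the left is at least $t/4$, and the second is whenever $\chi(K)\neq0$. The claim follows from (i) and (ii). ∎

From now on $\|h\|=\|Ah\|_{L^2}$, with real scalar product $(\cdot,\cdot)$. We also use

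$$\|h\|_\pm=\|\mu^{\pm\frac12}h\|,\qquad \|h\|_*=\|\langle K\rangle^{-1}h\|.$$

Since $\mu\ge1/t$, we have $\|h\|_-\le t^{1/2}\|h\|\le t\|h\|_+$.

**Lemma 4.3.** *We have $\|bh\|\lesssim\|b\|\|h\|$ and $\|bh\|_*\lesssim\|b\|_*\|h\|_*$. If $\mathcal B=(\mathcal B^X,\mathcal B^Y)$ is a pair of real symmetric matrix functions, then*

$$|(\mathcal B\cdot\nabla h,h)|+|(\mathcal B\cdot\nabla h,\chi^2h)|\lesssim t^2\|\mathcal B\|\,\|h\|_+^2. \tag{4.4}$$

*Proof.* If $\langle K''\rangle\le\langle K'\rangle$, concavity gives $\ell^s\le(\ell')^s+s(\ell'')^s$. Since $s\lambda_*<\lambda'$, (4.2) implies

$$A(K)\lesssim A(K')\,e^{\lambda'(\ell'')^s}. \tag{4.5}$$

The same holds for $A/\langle K\rangle$. By (4.3) and the Cauchy–Schwarz inequality,

$$\|\langle K\rangle^3e^{\lambda'\ell^s}\widehat b\|_{L^1}\lesssim\|b\|_* .$$

The product estimates follow from Young's inequality.

In the first term of (4.4), subtract $\int(\mathcal B\cdot\nabla Ah)\cdot Ah$. After integration by parts, this integral is bounded by $C\|\mathcal B\|\|h\|^2$. Let $K''$ be the frequency of $\mathcal B$. What remains of the left-hand side of (4.4) is at most

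$$C\iint\Gamma\,|\widehat{\mathcal B}(K'')|\,|\widehat h(K')|\,|A\widehat h(K)|,\qquad \Gamma=\langle K'\rangle\big(|A(K)-A(K')|+\chi(K)A(K)\big).$$

Where $\langle K'\rangle\le\langle K''\rangle$, (4.1) and (4.5) give $\Gamma\lesssim A(K'')\langle K'\rangle e^{\lambda'(\ell')^s}$. This region also contributes at most $C\|\mathcal B\|\|h\|^2\le Ct\|\mathcal B\|\|h\|_+^2$.

Where $\langle K''\rangle\le\langle K'\rangle$, we claim that

$$\Gamma\lesssim t^2\sqrt{\mu(K)\mu(K')}\;A(K')\,\langle K''\rangle^2e^{\lambda'(\ell'')^s}. \tag{4.6}$$

For the term with $\chi$, use (4.5), Lemma 4.2 and $\langle K'\rangle\le2\langle K\rangle\langle K''\rangle\le2t^2\mu(K)\langle K''\rangle$. For the difference, (4.5) suffices if $\langle K'\rangle\le2\langle K''\rangle$.

Otherwise, regard $A$ as a function of $\tau=\langle K\rangle$. Between $\langle K\rangle$ and $\langle K'\rangle$ we have $\tau\approx\langle K'\rangle$, and (4.5) holds with $A(\tau)$ on the left. By (4.2),

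$$\tau\,|\partial_\tau\log A|\lesssim(\ell')^s+t\le t^2\mu(K').$$

Integrating in $\tau$ proves (4.6), and Young's inequality gives (4.4). ∎

### 4.2. The good unknown

Let $e=z-\bar z=(r,w)$. We work on an interval ending at $T'$ on which $z$ exists and

$$\|e(t)\|\le t^{-3}. \tag{4.7}$$

Set $G=\mathbf e_1+\partial_2\bar V$, the vertical derivative of the full background velocity. Subtracting the equations gives

$$\partial_tr+\tfrac1M\nabla_L\cdot w=\mathcal E_r,\qquad \partial_tw+\tfrac1M\nabla_Lr+w_2G+w_1\partial_1\bar V=\mathcal E_w . \tag{4.8}$$

Here $\mathcal E=\mathcal B\cdot\nabla e+\mathcal Ce+f$, with

$$\mathcal B\cdot\nabla e=-U\cdot\nabla e-\kappa(R)(\nabla_L\cdot w,\nabla_Lr),$$

$$\mathcal Ce=-(w\cdot\nabla_L\bar R,\,0)-\big(\kappa(R)-\kappa(\bar R)\big)(\nabla_L\cdot\bar V,\nabla_L\bar R).$$

The matrices $\mathcal B$ are symmetric. For large $T_0$, the bound $[\bar z]\le C_0$, (4.7) and Lemma 4.3 yield

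$$\|\mathcal B\|\lesssim t^{-2},\qquad \|\mathcal Ce\|+\|\mathcal E-f\|_*\lesssim t^{-2}\|e\|. \tag{4.9}$$

The background is more regular than the error. We write $b\prec t^{-a}$ if $\|\langle K\rangle^Ne^{\lambda''\langle K\rangle^s}\widehat b\|_{L^1\cap L^2}\le C_Nt^{-a}$ for all $N$. By Lemma 4.2(ii), multiplication by $b\prec1$ is bounded for $\|\cdot\|$, $\|\cdot\|_\pm$ and $\|\nu^{\pm1/2}\cdot\|$.

Let $g=\partial_2\bar V_{1,\ne}$, which has zero $x$-average. From $[\bar z]\le C_0$ we get

$$g\prec1,\qquad \bar V,\ \ G-(1+g)\mathbf e_1,\ \ \nabla_L\cdot G,\ \ \partial_tG\prec t^{-1},\qquad \bar V_2,\ \ G_{2,0},\ \ \partial_tG_{2,0}\prec t^{-2}. \tag{4.10}$$

The dangerous term in (4.8) is $w_2G$, whose coefficient does not decay. A sound wave displaces the fluid vertically by approximately

$$\zeta=\mathcal Sr,\qquad \mathcal S=M\partial_2(1-\Delta_L)^{-1}.$$

We therefore introduce

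$$\widetilde w=w+\zeta G,\qquad \phi=(r,\widetilde w).$$

If $\bar V=0$ and $|\eta-kt|\gg1+|k|$, the curl of $\widetilde w$ is approximately $\nabla_L^\perp\cdot w+Mr$. This is the conserved quantity of [3]. To control long waves that are independent of $x$, we also use

$$\psi=t\,(1-\partial_Y^2)^{-1}(r,\widetilde w_2)_0 .$$

Since $|\mathcal S|\le M(1+p)^{-1/2}$, (1.6) and (4.9) give

$$\|\zeta\|+\|\nabla_L\zeta\|+t^{-1}\|\nabla\zeta\|\lesssim\|r\|,\qquad \|\mathcal S(\mathcal E_r-f_r)\|\lesssim t^{-1}\|e\|. \tag{4.11}$$

The change of unknown is triangular, so $\|\phi\|\approx\|e\|$.

**Lemma 4.4.** *There is a matrix multiplier $\mathcal M$ with $|\mathcal M|\le C_Mn$, where $C_M$ depends only on $M$, such that*

$$\partial_t\phi+\tfrac1M(\nabla_L\cdot\widetilde w,\nabla_Lr)=\mathcal B\cdot\nabla\phi+(1+g)\mathcal M\phi+\mathcal R+\widetilde f. \tag{4.12}$$

*Here $\|\widetilde f\|\lesssim\|f\|$ and*

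$$\|\mathcal R\|_-\lesssim\|\phi\|_++t^{-\frac12}\|\psi\|. \tag{4.13}$$

*In addition,*

$$\frac12\frac d{dt}\|\psi\|^2\ge-C\big(t^{-1}\|\phi\|+t\|f\|\big)\|\psi\|. \tag{4.14}$$

*Proof.* The first equation in (4.8) gives $\partial_t\zeta=w_2-\sigma+\mathcal S\mathcal E_r$, where

$$\widehat\sigma=\frac{(1+k^2)\widehat w_2-k(\eta-kt)\widehat w_1}{1+p}-(\partial_t\mathcal S)\widehat r,\qquad |\partial_t\mathcal S|\le\frac{M|k|}{1+p}.$$

Thus $\sigma_{\ne}=\Sigma e$ for a multiplier with $|\Sigma|\le(3+M)n$, while $\sigma_0=(1-\partial_Y^2)^{-1}w_{2,0}$. The term $w_2G$ cancels in the equation for $\widetilde w$, and we obtain

$$\begin{aligned}\partial_tr+\tfrac1M\nabla_L\cdot\widetilde w&=\tfrac1M\nabla_L\cdot(\zeta G)+\mathcal E_r,\\ \partial_t\widetilde w+\tfrac1M\nabla_Lr&=-\sigma G+G\,\mathcal S\mathcal E_r+\zeta\,\partial_tG-w_1\partial_1\bar V+\mathcal E_w .\end{aligned} \tag{4.15}$$

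Put $\widetilde f=f+(0,G\mathcal Sf_r)$. Any term bounded in $\|\cdot\|$ by $Ct^{-1}(\|\phi\|+\|\psi\|)$ satisfies (4.13). By (4.9)–(4.11), this applies to

$$\mathcal Ce,\qquad \mathcal B\cdot\nabla(0,\zeta G),\qquad G\,\mathcal S(\mathcal E_r-f_r),\qquad \zeta\,\partial_tG,\qquad w_1\partial_1\bar V,$$

$$\nabla_L\cdot(\zeta G)-(1+g)\partial_1\zeta,\qquad \sigma_{\neq}\big(G-(1+g)\mathbf e_1\big).$$

It also applies to $\sigma_0G$, since $\sigma_0=t^{-1}\psi_2-(1-\partial_Y^2)^{-1}(\zeta G_2)_0$.

Apart from $\mathcal B\cdot\nabla\phi$ and $\widetilde f$, we are left with $(1+g)(M^{-1}\partial_1\zeta,\,-(\Sigma e)\mathbf e_1)$. In this term we substitute

$$e=\big(\phi-(0,\zeta\mathbf e_1)\big)-(0,g\zeta\mathbf e_1)-\big(0,\zeta(G-(1+g)\mathbf e_1)\big).$$

The first piece, together with $M^{-1}\partial_1\zeta$, defines $\mathcal M\phi$. It involves no background coefficient, and $|\mathcal M|\le C_Mn$. The third piece has norm at most $Ct^{-1}\|r\|$. For the second piece, Lemma 4.2(iii) gives

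$$\big|\widehat{\Sigma(0,g\zeta\mathbf e_1)}(K)\big|\lesssim\mu(K)\int\langle K''\rangle|\widehat g(K'')|\,|\widehat r(K')|\,dK' .$$

Its $\|\cdot\|_-$ norm is therefore at most $C\|r\|_+$, also after multiplication by $1+g$. This proves (4.12) and (4.13).

To prove (4.14), average the equations for $r$ and $\widetilde w_2$ in (4.15). The left-hand side is a skew-symmetric wave system in $Y$. The right-hand sides are

$$\tfrac1M\partial_Y(\zeta G_2)_0+(\mathcal E_r)_0,\qquad \big(-\sigma G_2+\zeta\partial_tG_2+G_2\,\mathcal S\mathcal E_r-w_1\partial_1\bar V_2+\mathcal E_{w_2}\big)_0 .$$

Let $h\in\{\zeta,\sigma\}$ and $b\in\{G_2,\partial_tG_2\}$. For $k\neq0$ we have $|\widehat h|\lesssim n|\widehat e|$, so (1.7) gives $\|h_{\ne}\|_*\lesssim t^{-1}\|e\|$. By (4.10),

$$\|(bh)_0\|_*\lesssim\|b_0\|\,\|h_0\|+\|b_{\ne}\|\,\|h_{\ne}\|_*\lesssim t^{-2}\|e\|.$$

By (4.9)–(4.11), the other terms are bounded in $\|\cdot\|_*$ by $C(t^{-2}\|e\|+\|f\|)$. After applying $(1-\partial_Y^2)^{-1}$, both right-hand sides obey this bound in $\|\cdot\|$. Since $tA$ is nondecreasing in time, (4.14) follows. ∎

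### 4.3. The energy functional

*Proof of Proposition 3.2.* We choose the constants in order. First set $C_*=3C_M+1$, which fixes the weight. Since $|\mathcal M|\le3C_M\nu$ and $g\prec1$, there is then a constant $C_1$ such that

$$|(g\,\chi\mathcal M\phi,\phi)|\le C_1\|\nu^{\frac12}\chi\phi\|\,\|\nu^{\frac12}\phi\|. \tag{4.16}$$

The constant $C_1$ may be much larger than $C_*$. To absorb it, we define

$$\Theta=1+C_1^2\chi^2,\qquad E(t)=\|\Theta^{\frac12}\phi\|^2+\|\psi\|^2 .$$

Then $\|e\|\lesssim\sqrt E\lesssim t\|e\|$.

We differentiate $\frac12\|\Theta^{1/2}\phi\|^2$ using (4.12). The acoustic operator has a skew-Hermitian symbol and does not contribute. By (4.3) and $|\partial_t\chi|\lesssim\mu$, the derivatives of the weights contribute at least

$$\delta t^{-1-\delta}\|\ell^{\frac s2}\phi\|^2+C_*\|(\Theta\nu)^{\frac12}\phi\|^2-C\|\phi\|_+^2 .$$

The term $(\mathcal M\phi,\Theta\phi)$ is bounded in absolute value by $3C_M\|(\Theta\nu)^{1/2}\phi\|^2$. We split the term containing $g$ as

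$$(g\mathcal M\phi,\Theta\phi)=(g\,\chi\mathcal M\phi,\phi)+(g\,(1-\chi)\mathcal M\phi,\phi)+C_1^2(g\mathcal M\phi,\chi^2\phi).$$

By (4.16) and the definition of $\Theta$, the first part is bounded by $\frac12\|(\Theta\nu)^{1/2}\phi\|^2$. The second is bounded by $C\|\phi\|_+^2$, since $(1-\chi)n\lesssim\mu$. The third obeys the same bound by Lemma 4.2(ii) and (iii), because $g$ has zero average.

Finally, (4.4), (4.9) and (4.13) give

$$|(\mathcal B\cdot\nabla\phi+\mathcal R+\widetilde f,\ \Theta\phi)|\lesssim\|\phi\|_+^2+t^{-1}\|\psi\|^2+\|f\|\,\|\phi\| .$$

The choice of $C_*$ absorbs all the terms containing $\nu$. We add (4.14) and use

$$\|\phi\|_+^2=t^{-1}\|\phi\|^2+t^{-1-2\delta}\|\ell^{\frac s2}\phi\|^2 .$$

For almost every $t$, this gives

$$\frac12\frac{dE}{dt}\ge\big(\delta t^{-1-\delta}-C_2t^{-1-2\delta}\big)\|\ell^{\frac s2}\phi\|^2-\frac{C_2}tE-C_2\,t\|f\|\sqrt E .$$

Enlarge $T_0$ so that $\delta T_0^{\delta}\ge C_2$. Then

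$$\frac d{dt}\big(t^{C_2}\sqrt E\big)\ge-C_2\,t^{C_2+1}\|f\| .$$

We integrate from $t$ to $T'$ and use $\|\cdot\|\lesssim\|\cdot\|_{\mathcal G^{\lambda_2}}$. Since $t\ge2$, the multiplicative constants can be absorbed by taking $q$ large. We conclude that

$$\|e(t)\|\le d(t)\le t^{-4}.$$

For such $q$, (4.7) holds strictly at $t=T'$, and the last bound strictly improves (4.7) wherever it holds. The norm $\|e\|$ is continuous in time and controls the $H^6$ norm of $e$. A continuity argument and the local theory therefore extend the solution and the bound to $[T,T']$.

The solution does not depend on $\Lambda$, and $A\ge e^{\lambda_1\ell^s}$. Letting $\Lambda\to\infty$ gives $\|e(t)\|_{\mathcal G^{\lambda_1}}\le d(t)$. ∎
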